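\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}

\numberwithin{equation}{section}

\begin{document}
\title{Which K\"ahler groups lie in mapping class groups?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, up to finite covers, all homomorphisms from K\"ahler groups
to mapping class groups. If the surface has a boundary, then in every
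genus they factor through a product of closed surface groups and a free
abelian group. So a K\"ahler subgroup of such a mapping class group is
virtually a subdirect product of these. The same holds for Torelli groups.
We also show that a pure braid group of positive genus on at least two
strands cannot be realized by a smooth projective variety in
characteristic $p$, even after pro-$\ell$ completion. This answers a
question of Arapura.
\end{abstract}

\maketitle

Arapura \cite{arapura} proved that, apart from a few trivial cases, the
braid groups of a Riemann surface are not K\"ahler, that is, they are not
fundamental groups of compact K\"ahler manifolds. Veliche \cite{veliche}
and Hain \cite{hain} proved the same for mapping class groups in genus at
most $3$. These theorems exclude particular subgroups of mapping class
groups, and each does so by a computation special to the subgroup. On the
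other hand, mapping class groups contain many K\"ahler groups. There are
products of surface groups, together with their K\"ahler subgroups, and
there are groups coming from complete families of curves, such as those
of Kodaira. Our aim is to show that every homomorphism from a K\"ahler
group to a mapping class group has one of these two origins, and that the
two cannot be mixed.

The main result is theorem~\ref{thm:main}. Let $X$ be compact K\"ahler and
let $\rho:\pi_1(X)\to\Mod(S)$ be any homomorphism. After passing to a finite
cover of $X$, there are two possibilities. In the first, $\rho$ factors
through a product of closed surface groups and a free abelian group. In
the second, $S$ is closed, and it can be cut into pieces each of which
varies in a family of complex dimension at least two; these families are
alternately holomorphic and antiholomorphic. So a single boundary
component, in any genus, forces the first possibility. We deduce in
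theorem~\ref{thm:sub} that a K\"ahler subgroup of the mapping class group of
a surface with boundary is virtually a subdirect product of closed surface
groups and a free abelian group. This also holds for subgroups of Torelli
groups, and of mapping class groups of genus at most $2$. It is the answer
that Py \cite{py} found for Coxeter groups and right-angled Artin groups.
In particular, the mapping class group of a surface with boundary has no
K\"ahler subgroup of finite index unless it is virtually abelian.

Here is an outline of the proof. Cut $S$ into pieces on which $\rho$ is
irreducible. The harmonic map theory of Daskalopoulos, Mese and Wentworth
\cite{dm,dw}, followed by a factorization argument of a familiar kind,
shows that on each piece $\rho$ is cyclic, or comes from a curve, or comes
from a holomorphic or antiholomorphic family of dimension at least two.
The new point is how the pieces fit together. Each puncture of a piece has
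an Euler class in $H^2(X)$. The two classes at a cutting curve add up to
zero, and the class at a boundary component is zero. Now these classes
have nonzero square exactly for pieces of the third kind. So this kind
spreads from one piece to the whole surface, and it cannot reach a
boundary. If it is absent, the Hodge index theorem allows us to split off
the Dehn twists along the cutting curves.

The last section is independent of the others. Arapura asked whether the
prime to $p$ completion of a pure braid group of positive genus can come
from a smooth projective variety in characteristic $p$.
Theorem~\ref{thm:p} says that it cannot, and that a single prime
$\ell\ne p$ already detects this. Tate's theorem on abelian varieties
takes the place of Hodge theory.

We do not decide whether the mapping class group of a closed surface of
genus at least $4$ is K\"ahler \cite{farb,hain}. Remark~\ref{rmk:open} says
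what our results give in that case.

Manifolds and varieties are connected, and base points are suppressed. A
finite cover is unramified. A \emph{fibration} is a surjective holomorphic
map with connected fibres onto a compact Riemann surface. Until the last
section, $X$ is a compact K\"ahler manifold of complex dimension $d$, with
K\"ahler form $\omega$ and universal cover $\tilde X$.

\section{Some Euler classes on mapping class groups}

Let $S$ be a compact oriented surface, possibly with boundary, with a
finite set of interior marked points whose complement has negative Euler
characteristic. The group $\Mod(S)$ consists of the isotopy classes of
orientation preserving diffeomorphisms which preserve the marked set and
fix $\partial S$ pointwise. A \emph{multicurve} $\sigma$ is a possibly empty
set of disjoint, pairwise nonisotopic, essential and nonperipheral simple
closed curves. Its \emph{pieces} are the components of the complement of
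$\sigma$, $\partial S$ and the marked points. We regard a piece $Y$ as a
punctured surface, with pure mapping class group $\PMod(Y)$ and
Teichm\"uller space $\cT(Y)$. For a puncture $x$ of $Y$, let
$$\psi_x\in H^2(\PMod(Y),\Z)$$
be the first Chern class of the equivariant line bundle on $\cT(Y)$ formed
by the cotangent lines at $x$.

Let $\Mod(S,\sigma)$ be the subgroup of $\Mod(S)$ fixing each marked point
and each oriented curve of $\sigma$. Let $E$ be the set of components of
$\sigma\cup\partial S$. There is a central extension \cite[\S 3.6]{fm}
\begin{equation}\label{eq:ext}
1\to \Z^E\to \Mod(S,\sigma)\to \prod_Y \PMod(Y)\to 1
\end{equation}
whose kernel is generated by Dehn twists. A curve $c\in\sigma$ gives two
punctures $x,x'$, possibly of the same piece, and we set
$e_c=\psi_x+\psi_{x'}$. A boundary component $c$ gives one puncture $x$, and
we set $e_c=\psi_x$. The next lemma is well known.

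\begin{lemma}\label{lemma:lift}
A homomorphism $\beta:Q\to\prod_Y\PMod(Y)$ lifts to $\Mod(S,\sigma)$ if and
only if $\beta^*e_c=0$ in $H^2(Q,\Z)$ for all $c\in E$.
\end{lemma}

\begin{proof}
Given complex structures on the pieces, one rebuilds $S$ by replacing the
punctures adjacent to $E$ with their circles of directions, and then
gluing the circles in pairs or parametrizing them. An isometric gluing is
a ray in $T_x\otimes T_{x'}$, and an isometric parametrization is a ray in
$T_x$. These choices form a torus bundle over the product of the moduli
stacks of the pieces, and \eqref{eq:ext} is its homotopy sequence. So the
class of the extension is $(-e_c)_{c\in E}$.
\end{proof}

By a \emph{holomorphic family} with monodromy $\rho:\pi_1(X)\to\PMod(Y)$, we
mean a $\rho$-equivariant holomorphic map $u:\tilde X\to\cT(Y)$. This is
the same thing as a smooth family of pointed curves over $X$. An
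\emph{antiholomorphic family} is defined in the same way. The \emph{sign}
of a family is $+1$ in the first case and $-1$ in the second. Its
\emph{dimension} is the complex dimension of its image in moduli space.
We use the same symbol for a class in $H^2(\pi_1(X))$ and its image in
$H^2(X)$.

\begin{lemma}\label{lemma:pos}
Let $\rho$ be the monodromy of a family of dimension at least $2$ and sign
$\epsilon$. For every puncture $x$ of $Y$,
$$\epsilon\int_X\rho^*\psi_x\wedge\omega^{d-1}>0,\qquad
\int_X(\rho^*\psi_x)^2\wedge\omega^{d-2}>0.$$
\end{lemma}

\begin{proof}
The Takhtajan--Zograf metric of the cusp $x$ \cite{tz} is an invariant
K\"ahler metric on $\cT(Y)$. By Wolpert \cite{wolpert}, a positive multiple
of its K\"ahler form is the Chern form of an invariant metric on the
cotangent line bundle at $x$. Hence $\epsilon\rho^*\psi_x$ is represented by
a semipositive $(1,1)$-form on $X$, which has rank at least $2$ on a
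nonempty open set.
\end{proof}

When $d\ge2$, put $\langle a,b\rangle=\int_X a\wedge b\wedge\omega^{d-2}$ for
$a,b\in H^{1,1}(X,\R)$. By the Hodge index theorem this form is
Lorentzian, so
\begin{equation}\label{eq:index}
a\ne0,\quad \langle a,a\rangle=\langle a,b\rangle=0,\quad
\langle b,b\rangle\ge0\quad\Longrightarrow\quad b\in\R a.
\end{equation}
We identify fibrations which differ by an isomorphism of their targets.

\begin{lemma}\label{lemma:fibres}
The class of a fibre of a fibration is nonzero in $H^2(X,\R)$. The fibre
classes of two distinct fibrations are linearly independent.
\end{lemma}

\begin{proof}
A fibre has positive volume, which gives the first claim. For the second,
we may assume $d\ge2$. If the fibre classes of $f$ and $f'$ are
proportional, their product is zero. The pullback by $f'$ of an area form
is semipositive, so it then vanishes on the smooth fibres of $f$. Thus $f'$
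factors through $f$. As the fibres of $f'$ are connected, $f'=f$.
\end{proof}

\section{Homomorphisms from K\"ahler groups}

If $\rho$ takes values in $\Mod(S,\sigma)$, we write $\rho_Y$ for the induced
homomorphism to $\PMod(Y)$.

\begin{thm}\label{thm:main}
Let $X$ be a compact K\"ahler manifold, and let $\rho:\pi_1(X)\to\Mod(S)$ be
a homomorphism. After replacing $X$ by a finite cover, one of the
following holds.
\begin{enumerate}
\item[(A)] There are fibrations $f_i:X\to C_i$ onto curves of genus at
least $2$, for $i=1,\dots,k$ with $k\ge0$, and a homomorphism
$\alpha:\pi_1(X)\to\Z^r$, such that $\rho$ is a composite of homomorphisms
$$\pi_1(X)\xrightarrow{(f_{1*},\dots,f_{k*},\alpha)}
\pi_1(C_1)\times\dots\times\pi_1(C_k)\times\Z^r\longrightarrow\Mod(S).$$
\item[(B)] The surface $S$ has no boundary, and $\rho$ takes values in
$\Mod(S,\sigma)$ for some multicurve $\sigma$. For every piece $Y$, $\rho_Y$
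is the monodromy of a holomorphic or antiholomorphic family of dimension
at least $2$. The families on the two sides of any curve of $\sigma$ have
opposite signs.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:converse}
Case (B) has a converse. By lemma~\ref{lemma:lift}, families on the pieces
come from a homomorphism $\rho$ exactly when every $e_c$ pulls back to zero
in $H^2(X,\Z)$. Then $\rho$ is unique up to a homomorphism
$\pi_1(X)\to\Z^E$. For instance, a holomorphic family with marked points
can always be glued to its mirror image. Families of dimension $2$ with
one marked point exist in every genus $g\ge3$ (see the proof of
corollary~\ref{cor:noembed}). So (B) occurs both with $\sigma$ empty and
with $\sigma$ nonempty.
\end{rmk}

We begin the proof with a single piece. A subgroup of $\PMod(Y)$ is
\emph{sufficiently large} if it contains two pseudo-Anosov elements with
different pairs of invariant foliations. The analytic input is the compact
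case of \cite[cor 1.3]{dm}. It rests on the existence theorem of \cite{dw};
see also \cite{sun} for the fact that the harmonic map avoids the boundary
of the Weil--Petersson completion.

\begin{thm}[Daskalopoulos--Mese]\label{thm:dm}
If $\rho:\pi_1(X)\to\PMod(Y)$ has sufficiently large image, then there is a
$\rho$-equivariant map $u:\tilde X\to\cT(Y)$ which is pluriharmonic for the
Weil--Petersson metric. If the real rank of $u$ is at least $3$ at some
point, then $u$ is holomorphic or antiholomorphic.
\end{thm}

Maps of lower rank are handled as in the work of Sampson \cite{sampson},
Jost--Yau \cite{jy} and Carlson--Toledo \cite{ct}. We give the details,
since our target is neither complete nor locally symmetric. The
construction of a fibration from disjoint divisors follows
Totaro \cite{totaro}.

\begin{prop}\label{prop:piece}
Suppose that the image $G$ of $\rho:\pi_1(X)\to\PMod(Y)$ is torsion free
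and sufficiently large. Then either $\rho$ is the monodromy of a
holomorphic or antiholomorphic family of dimension at least $2$, or $\rho$
factors through $f_*:\pi_1(X)\to\pi_1(C)$ for a fibration $f:X\to C$ onto a
curve of genus at least $2$.
\end{prop}

\begin{proof}
Since $G$ is not abelian, the bound on the genus will be automatic. If
$d=1$, take $f$ to be the identity. Suppose $d\ge2$, and let $u$ be given by
theorem~\ref{thm:dm}. We may assume that its real rank is at most $2$
everywhere.

The Weil--Petersson metric is real analytic, it has negative sectional
curvature, and its geodesics minimize distance (see \cite[\S3]{dw} for the
last two facts). A pluriharmonic map is harmonic for the flat metric in
any holomorphic chart, so $u$ is real analytic. The group $G$ acts freely
and properly discontinuously on $\cT(Y)$. Thus $u$ is nonconstant, and it
descends to a map $v:X\to\cT(Y)/G$ inducing $\rho$.

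Suppose that the maximal rank is $1$. On a small open set we have
$u=\gamma\circ h$, where $\gamma$ is a unit speed curve and $dh\ne0$. The
harmonic map equation reads
$|dh|^2\nabla_{\gamma'}\gamma'+(\Delta h)\gamma'=0$. Its two terms are
orthogonal, so $\gamma$ is a geodesic. The maximal geodesic $L$ extending
$\gamma$ is a closed real analytic submanifold of $\cT(Y)$, so it contains
$u(\tilde X)$ by analytic continuation. Then $G$ preserves $L$. A group
acting freely and properly discontinuously on an interval is cyclic, so
this is impossible.

The maximal rank is therefore $2$. We claim that $\ker du$ is a complex
hyperplane at each point of rank $2$. Let $\Pi$ be the image of $du$ there.
Pluriharmonicity says that $\nabla^{0,1}(du|_{T^{1,0}})=0$. Apply
$\nabla^{0,1}$ again. Since the curvature of $X$ has type $(1,1)$, the
curvature $R$ of $\cT(Y)$ satisfies
$$R(du(\bar\xi),du(\bar\eta))\,du(\zeta)=0
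\qquad\text{for all }\xi,\eta,\zeta\in T^{1,0}.$$
If $du(T^{1,0})$ were all of $\Pi\otimes\C$, then $\Pi$ would have sectional
curvature zero. So $du(T^{1,0})$ is a line, which proves the claim.

Let $Z\subset X$ be the closed set where $v$ has rank at most $1$. By
Sard's theorem in the form \cite[3.4.3]{federer}, $v(Z)$ has zero
$2$-dimensional Hausdorff measure. Since $v(X)$ has positive measure, we
can choose $y\in v(X)-v(Z)$. Let $F_0$ be a component of $v^{-1}(y)$. Near
$F_0$ the map $v$ has constant rank $2$, and so the plane
$dv(T_xX)\subset T_y(\cT(Y)/G)$ does not depend on $x\in F_0$. Compose $v$
with a local projection onto this plane. The result is a submersion near
the compact fibre $F_0$, whose differential has the same kernel as $dv$.
By Ehresmann's theorem, $F_0$ has a neighbourhood diffeomorphic to
$F_0\times D$, where $D$ is a disc, such that $v$ is constant on each slice
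$F_t$. By the claim, the $F_t$ are compact complex hypersurfaces. They are
disjoint and homologous, so $[F_0]^2=0$.

Next we find a holomorphic map from $X$ onto a curve which contracts
$F_0$. Take two other slices $F_s,F_t$. The line bundle
$\mathcal O(F_s-F_t)$ lies in the kernel of $\Pic^0(X)\to\Pic^0(F_0)$. If
this kernel is finite, then $mF_s-mF_t$ is the divisor of a meromorphic
function for some $m>0$. This function is a holomorphic map $X\to\PP^1$,
and it is constant on $F_0$ because it has no poles there. If the kernel
is infinite, then the cokernel $T$ of $\Alb(F_0)\to\Alb(X)$ is a nonzero
torus. The map $X\to T$ is nonconstant and contracts $F_0$. Let $\theta$ be
the pullback of a K\"ahler form on $T$. By \eqref{eq:index}, $[\theta]$ is a
multiple of $[F_0]$. So $\langle\theta,\theta\rangle=0$, which means that the
image of $X$ in $T$ is a curve.

In either case, Stein factorization gives a fibration $f:X\to C$
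contracting $F_0$. The pullback of an area form pairs to zero with
$[F_t]=[F_0]$, so $f$ contracts every $F_t$. Hence $dv$ vanishes on
$\ker df$ over a nonempty open set, and by analyticity it does so wherever
$df\ne0$. It follows that $v$ is constant on the smooth fibres of $f$. Since
$f$ is open, $v$ is constant on all of its fibres. So $v$ factors through a
continuous map on $C$, and $\rho$ factors through $f_*$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Consider the multicurves $\sigma$ for which $\rho$ maps a finite index
subgroup into $\Mod(S,\sigma)$. The empty multicurve is one of them. Choose
one with the largest number of curves. Mapping class groups are virtually
torsion free, so after passing to a finite cover we can assume that $\rho$
takes values in $\Mod(S,\sigma)$, and that the image $G_Y$ of each $\rho_Y$ is
torsion free. By maximality, $G_Y$ preserves no nonempty multicurve in
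$Y$. Such a group is finite, virtually cyclic or sufficiently large
\cite[thm 4.6]{mp}.

Call $Y$ \emph{large} if $\rho_Y$ is the monodromy of a holomorphic or
antiholomorphic family of dimension at least $2$, and \emph{small}
otherwise. By proposition~\ref{prop:piece}, if $Y$ is small, then $\rho_Y$
factors through a homomorphism to $\Z$, or through a fibration onto a curve
of genus at least $2$. Together with lemma~\ref{lemma:pos}, this shows that
for every puncture $x$ of $Y$,
\begin{equation}\label{eq:square}
Y\text{ is large}\iff(\rho_Y^*\psi_x)^2\ne0\text{ in }H^4(X,\R).
\end{equation}
The homomorphism $(\rho_Y)_Y$ has the lift $\rho$. So
lemma~\ref{lemma:lift} gives the relations
\begin{equation}\label{eq:rel}
\begin{split}
\rho_Y^*\psi_x&=-\rho_{Y'}^*\psi_{x'}\quad\text{at each curve of }\sigma,\\
\rho_Y^*\psi_x&=0\quad\text{at each component of }\partial S.
\end{split}
\end{equation}

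Suppose that some piece is large. By \eqref{eq:square} and
\eqref{eq:rel}, its neighbours are large, and it is not adjacent to
$\partial S$. Since $S$ is connected, all the pieces are large and
$\partial S$ is empty. The first inequality of lemma~\ref{lemma:pos},
combined with \eqref{eq:rel}, shows that the signs on the two sides of a
curve are opposite. This is case (B).

Now suppose that every piece is small. Let $f_i:X\to C_i$,
$i=1,\dots,k$, be the \emph{distinct} fibrations used to factor the
$\rho_Y$. Collecting the homomorphisms to $\Z$ as well, we can write
$(\rho_Y)_Y$ as a composite
$$\pi_1(X)\xrightarrow{\ p\ }Q=\pi_1(C_1)\times\dots\times\pi_1(C_k)\times\Z^s
\xrightarrow{\ \beta\ }\prod_Y\PMod(Y),$$
where each component of $\beta$ depends on a single $\pi_1(C_i)$ or on a
single copy of $\Z$. Let $u_i\in H^2(Q,\Z)$ be the pullback of the
orientation class of $C_i$. Each $\beta^*\psi_x$ is zero or an integer
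multiple of one $u_i$. Therefore each $\beta^*e_c$ is an integer
combination of at most two of the $u_i$. It pulls back to zero on $X$ by
\eqref{eq:rel}, while $u_i$ pulls back to the fibre class of $f_i$.
Lemma~\ref{lemma:fibres} implies that $\beta^*e_c=0$ already in
$H^2(Q,\Z)$.

By lemma~\ref{lemma:lift}, $\beta$ has a lift
$\tilde\beta:Q\to\Mod(S,\sigma)$. The homomorphisms $\rho$ and
$\tilde\beta\circ p$ agree modulo the central subgroup $\Z^E$, so their
ratio is a homomorphism $\tau:\pi_1(X)\to\Z^E$. Then $\rho$ is the
composite of $(p,\tau):\pi_1(X)\to Q\times\Z^E$ with
$(q,z)\mapsto\tilde\beta(q)z$. This is case (A).
\end{proof}

\section{K\"ahler subgroups}

The boundary is not the only obstruction to case (B).

\begin{thm}\label{thm:sub}
Let $H\subseteq\Mod(S)$ be a subgroup. Suppose that at least one of the
following holds:
\begin{enumerate}
\item $\partial S$ is nonempty;
\item $S$ has genus at most $2$;
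\item the image of $H$ in $GL(H_1(S,\Q))$ is virtually solvable.
\end{enumerate}
Then every homomorphism $\pi_1(X)\to H$ satisfies (A) on a finite cover of
$X$. In particular, every K\"ahler subgroup of $H$ has a finite index
subgroup which is a subdirect product of closed orientable surface groups
of genus at least $2$ and a free abelian group.
\end{thm}

\begin{proof}
We have to exclude (B), and under assumption (1) there is nothing to do.
So suppose that (B) holds, and let $Y$ be a piece, of genus $h$ with $m$
punctures. After conjugating the complex structure of $X$ if necessary, we
have a holomorphic family of $m$-pointed curves of dimension at least $2$.
The coarse moduli spaces $M_{0,m}$ and $M_{1,m}$ are affine, so $h\ge2$.

We claim that the underlying unpointed curves are all isomorphic. Under
(2), this is because $M_2$ is affine. Under (3), their first homology is a
subquotient of $H_1(S,\Q)$, so its monodromy group is virtually solvable.
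By Deligne \cite[4.2.9]{deligne}, the identity component of the Zariski
closure of this group is semisimple. (His argument needs only the theorem
of the fixed part, which holds over a compact K\"ahler base.) So the
monodromy is finite. On a finite cover, the period map then takes values
in the Siegel space, which is a bounded domain. It is therefore constant,
and the claim follows from Torelli's theorem.

On a further finite cover, the unpointed family is a product $C\times X$.
The marked points become holomorphic maps $x_1,\dots,x_m:X\to C$ with
disjoint graphs. For $i\ne j$, the map $(x_i,x_j):X\to C\times C$ misses
the diagonal. So it is not surjective, and its rank is at most $1$. Hence
$(x_1,\dots,x_m)$ has rank at most $1$, a contradiction.

For the last statement, apply (A) to an inclusion. The maps $f_{i*}$ are
surjective, and we can replace $\Z^r$ by the image of $\alpha$.
\end{proof}

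Torelli groups satisfy (3). So do braid groups of closed surfaces of genus
at least $2$, viewed inside mapping class groups by the Birman sequence.
The conclusion of the theorem cannot be improved. Closed orientable
surface groups embed in Artin braid groups \cite{cw}, and so do their
products with each other and with $\Z^r$, by juxtaposition. Artin braid
groups satisfy (1). This gives the first part of the next corollary.

\begin{cor}
Let $\Gamma$ be a K\"ahler group.
\begin{enumerate}
\item It virtually embeds in the mapping class group of some surface with
boundary if and only if it is virtually a subdirect product of closed
surface groups and a free abelian group. In that case it virtually embeds
in an Artin braid group.
\item If $\Gamma$ is nonelementary word hyperbolic, and embeds in a group
$H$ as in theorem~\ref{thm:sub}, then it is virtually a closed surface
group. In particular, $H$ contains no cocompact lattice of $PU(n,1)$ with
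$n\ge2$.
\end{enumerate}
\end{cor}

\begin{proof}
For (2), pass to a finite index subgroup which is a subdirect product as
in the theorem. It is torsion free. In a torsion free nonelementary
hyperbolic group, finitely many nontrivial normal subgroups intersect
nontrivially. So one of the projections is injective.
\end{proof}

\begin{cor}
If $\partial S\ne\emptyset$ and $\Mod(S)$ is not virtually abelian, then no
finite index subgroup of $\Mod(S)$ is K\"ahler.
\end{cor}

\begin{proof}
Suppose that $\pi_1(X)$ is such a subgroup, and apply the proof of
theorem~\ref{thm:main} to the inclusion. A finite index subgroup fixes no
curve, so $\sigma$ is empty. The unique piece $Y$ is small, because
$\partial S\ne\emptyset$. It is not a thrice punctured sphere, by the
assumption on $\Mod(S)$. The group $G_Y$ is torsion free and of finite
index in $\PMod(Y)$. So it is nonabelian free if $\dim_\C\cT(Y)=1$, and it
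contains $\Z^2$ otherwise. As it is not cyclic, $\rho_Y$ factors through a
surjection $\pi_1(X)\to\pi_1(C)$, where $C$ has genus at least $2$. The
kernel of $\rho_Y$ is central and $\pi_1(C)$ has trivial centre. Therefore
$G_Y\cong\pi_1(C)$, which is neither free nor contains $\Z^2$.
\end{proof}

There is also a consequence whose statement involves no K\"ahler groups.
Write $\Mod_{g,n}$ for the mapping class group of a closed surface of genus
$g$ with $n$ marked points.

\begin{cor}\label{cor:noembed}
If $g\ge3$, then no finite index subgroup of $\Mod_{g,1}$ or of
$\Mod_{2g,0}$ embeds in a group $H$ as in theorem~\ref{thm:sub}.
\end{cor}

\begin{proof}
Gluing a surface to its mirror image embeds $\Mod_{g,1}$ in $\Mod_{2g,0}$,
so we need only treat $\Mod_{g,1}$. The boundary of the Satake
compactification of $M_g$ has codimension $2$. So there is a smooth
nonisotrivial family $X\to B$ of genus $g$ curves over a complete curve.
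The projection $X\times_BX\to X$, with its diagonal section, is a family
of dimension $2$. Its monodromy $\pi_1(X)\to\Mod_{g,1}$ restricts to the
point pushing map on a fibre of $X\to B$, and this map is injective.

Suppose that an embedding exists. By theorem~\ref{thm:sub}, on some finite
cover of $X$ we get a homomorphism $(f_{1*},\dots,f_{k*},\alpha)$ which is
injective on $\pi_1(F)$, where $F$ is any component of a fibre over $B$. As
before, a single component must be injective, and it cannot be $\alpha$. If
$f_i|_F$ is injective on $\pi_1$, then it lifts to a holomorphic homotopy
equivalence from $F$ to a finite cover of $C_i$. This lift is an
isomorphism. So the curves $F$ fall into finitely many isomorphism
classes, and hence so do the fibres of the original family. This is a
contradiction.
\end{proof}

\begin{rmk}\label{rmk:open}
Suppose that $g\ge2$, and that $\pi_1(X)$ has finite index in $\Mod_{g,0}$.
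Proposition~\ref{prop:piece} shows that, up to a finite cover and complex
conjugation, the inclusion is induced by a holomorphic map $X\to M_g$ whose
image has dimension at least $2$. For $g\ge4$, we can neither construct nor
exclude such a complete subvariety. Hain \cite{hain} conjectures that a
finite index subgroup is never the fundamental group of a smooth complete
subvariety of $M_g$.
\end{rmk}

\section{Braid groups in characteristic $p$}

Let $\Sigma$ be a closed oriented surface of genus $g$, and let $P_n(g)$ be
its pure braid group on $n$ strands. The maximal pro-$\ell$ quotient of a
profinite group is a quotient of its maximal prime to $p$ quotient. So the
following theorem answers the question at the end of \cite{arapura}.

\begin{thm}\label{thm:p}
Let $X$ be a smooth projective variety over an algebraically closed field
of characteristic $p>0$, and let $\ell\ne p$ be a prime. If $g\ge1$ and
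$n\ge2$, then the maximal pro-$\ell$ quotient of $\pi_1^{et}(X)$ is not
isomorphic to the pro-$\ell$ completion of $P_n(g)$.
\end{thm}

Assume that there is such an isomorphism. By specialization
\cite[exp.~X]{sga}, we can take the ground field to be $\bar\F_p$. After
multiplying by $\PP^1$, we can assume that $\dim X\ge2$. We use cohomology
with coefficients in $\bar\Q_\ell$, which we identify with $\C$, and we omit
Tate twists. Let $A$ be the Albanese variety of $X$, and set
$$V=H^1(X)=H^1(A),\qquad K=\ker\left(\wedge^2V\to H^2(X)\right).$$

Let $U=H^1(\Sigma,\C)$, with a symplectic basis $e_1,f_1,\dots,e_g,f_g$. Let
$\wedge^2_0U$ be the kernel of the intersection form $\wedge^2U\to\C$.

\begin{lemma}\label{lemma:K}
There is a decomposition $V=V_1\oplus\dots\oplus V_n$ into copies of $U$
for which
$$K=\bigoplus_i\wedge^2_0V_i\oplus\bigoplus_{i<j}\C\,\delta_{ij},$$
where, with superscripts indicating the copy,
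$$\delta_{ij}=\frac1g\sum_k\left(e_k^i\wedge f_k^i+e_k^j\wedge f_k^j\right)
-\sum_k\left(e_k^i\wedge f_k^j+e_k^j\wedge f_k^i\right).$$
The image $a_i\in H^2(X)$ of $e_k^i\wedge f_k^i$ does not depend on $k$. The
classes $a_1,\dots,a_n$ are linearly independent, and $a_ia_j=0$ for all
$i,j$.
\end{lemma}

\begin{proof}
With coefficients $\Z/\ell^r$, the cohomology of the pro-$\ell$ fundamental
group maps to that of the space isomorphically in degree $1$ and
injectively in degree $2$. This is true in both the \'etale and the
topological setting. Passing to the limit, we can therefore compute
$(V,K)$ on the configuration space of $\Sigma$. Its $H^1$ is
$H^1(\Sigma^n)$, and the kernel of the restriction map on $H^2(\Sigma^n)$
is spanned by the classes of the diagonals \cite[thm 1.1 and its
proof]{arapura}. The algebra $H^*(\Sigma^n)$ is the quotient of $\wedge^*V$
by the ideal generated by the $\wedge_0^2V_i$, and $\delta_{ij}$ represents
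the $ij$th diagonal. This gives $K$, and the independence of the $a_i$.
Finally, $a_i^2=0$ and $a_ia_j=a_i\delta_{ij}$ hold in $H^*(\Sigma^n)$.
\end{proof}

\begin{lemma}
The theorem holds if $n=2$ or $g=1$.
\end{lemma}

\begin{proof}
If $n=2$, the image of $\wedge^4V$ in $H^4(X)$ is spanned by $a_1a_2=0$. So
an ample class on $A$ pulls back to a class of square zero, and the image
of $X$ in $A$ is a curve. Then $\wedge^2V\to H^2(X)$ factors through $H^2$ of
the normalization of this curve. This contradicts the independence of
$a_1$ and $a_2$.

If $g=1$ and $n\ge3$, the Malcev Lie algebra of $P_n(1)$ is not
quadratically presented \cite{bez}, \cite[\S10]{dps}. But the $\ell$-adic
Malcev Lie algebra of a smooth projective variety over $\bar\F_p$ is
quadratically presented \cite{pridham}.
\end{proof}

From now on, $g\ge2$ and $n\ge3$. We would like to say that the span of the
$a_i$ is too large an isotropic space for the Hodge index theorem. To do
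so, we must show that it consists of algebraic classes, and that it is
defined over $\R$.

The \emph{support} of $x\in\wedge^2V$ is the smallest subspace $W$ with
$x\in\wedge^2W$, and the \emph{rank} of $x$ is $\dim W$. Call a subspace
\emph{graded} if it is the sum of its intersections with the $V_i$. If an
element of $K$ involves $\delta_{ij}$, then its block in $V_i\otimes V_j$ has
rank $2g$. Therefore
\begin{equation}\label{eq:small}
x\in K,\ \operatorname{rank}x<2g\quad\Longrightarrow\quad
x\in\bigoplus_i\wedge^2V_i,\text{ and its support is graded.}
\end{equation}
In particular, an element of $K$ of rank $2$ lies in a single
$\wedge^2V_i$.

Choose a field of definition $\F_q$ for $X\to A$, and let $\Phi$ be the
Frobenius acting on $V$. By Tate \cite{tate}, $\Phi$ is semisimple and
$$N:=\{x\in\wedge^2V\mid \Phi x=qx\}=\NS(A/\F_q)\otimes\C.$$
The right side gives $N$ a complex conjugation $x\mapsto\bar x$. It
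preserves $K\cap N$, because this is the kernel of the map to
$\NS(X)\otimes\C\subseteq H^2(X)$. It also preserves ranks. Indeed, a
polarization identifies $x$ with an element $e$ of the semisimple algebra
$\End(A)\otimes\C$, having the same rank on $V$. This rank is the largest
number of nonzero eigenvalues of a product $e'e$, and the characteristic
polynomials of endomorphisms of $A$ have rational coefficients.

\begin{lemma}
After enlarging $q$, the map $\Phi$ preserves each $V_i$, and it acts on all
of them by the same symplectic similitude of $U$, with multiplier $q$.
\end{lemma}

\begin{proof}
The union of the supports of the rank $2$ elements of $K$ is
$\bigcup V_i$. So $\Phi$ permutes the $V_i$, and we can assume that it
preserves each of them. It then preserves $\wedge_0^2V_i=K\cap\wedge^2V_i$,
so it acts on $V_i$ by a similitude $\Phi_i$, with some multiplier $\mu_i$.
Moreover, $\Phi\delta_{ij}$ is a multiple of $\delta_{ij}$ modulo
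$\wedge_0^2V_i\oplus\wedge_0^2V_j$. Comparing the three blocks gives
$\mu_i=\mu_j=\mu$ and $\Phi_i=\Phi_j$. Finally $\mu^{gn}=\det\Phi=q^{gn}$,
so $\mu=q$ after a finite extension.
\end{proof}

We can now choose the symplectic basis of $U$ to consist of eigenvectors.
Then $e_k^i\wedge f_k^i\in N$, and so $a_i\in\NS(X)\otimes\C$.

\begin{lemma}\label{lemma:real}
Complex conjugation on $\NS(X)\otimes\C$ permutes the lines $\C a_i$.
\end{lemma}

\begin{proof}
Put $x_k=e_k^1\wedge f_k^1$. By symmetry, it is enough to show that the
support of $\bar x_1$ lies in a single $V_i$. Each $\bar x_k$ has rank $2$
and their sum has rank $2g$. So their supports $W_k$ are independent
planes. For $k\ne l$, the difference $\bar x_k-\bar x_l$ lies in $K$ and has
support $W_k\oplus W_l$.

Suppose first that $g\ge3$. By \eqref{eq:small}, the space
$W_1=(W_1\oplus W_2)\cap(W_1\oplus W_3)$ is graded, and so is $W_2$. If
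$W_1$ does not lie in a single $V_i$, then $\bar x_1\in V_i\wedge V_j$ for
some $i\ne j$. By \eqref{eq:small} again, $\bar x_2$ has the same component
in $V_i\wedge V_j$. Since $W_2$ is a graded plane, this forces
$\bar x_2=\bar x_1$, which is absurd.

Now let $g=2$. Put $y_i=e_1^i\wedge f_1^i-e_2^i\wedge f_2^i$. It is enough
to show that $\bar y_1$ lies in some $\wedge^2V_i$. Let $U_k$ be the span of
$e_k$ and $f_k$. Suppose that $\Phi$ has a common eigenvalue on $U_1$ and
$U_2$. We can arrange that it belongs to $e_1$ and $e_2$. Then for every
$t\in\R$,
$$(e_1^1-te_2^1)\wedge(tf_1^1+f_2^1)
=e_1^1\wedge f_2^1+t\,y_1-t^2e_2^1\wedge f_1^1$$
is an element of $K\cap N$ of rank $2$. Its conjugate lies in some
$\wedge^2V_i$. One value of $i$ occurs for infinitely many $t$, and then
$\bar y_1\in\wedge^2V_i$.

It remains to treat the case where there is no common eigenvalue. Then
$N\cap\wedge^2_0V_i=\C y_i$, so $K\cap N$ is spanned by the $y_i$ and the
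$\delta_{ij}$. In other words, it consists of the elements
$$\sum_{i,j}m_{ij}\,e_1^i\wedge f_1^j+\sum_{i,j}m'_{ij}\,e_2^i\wedge f_2^j,$$
where $m$ is any symmetric matrix, $m'_{ij}=m_{ij}$ for $i\ne j$, and
$m'_{ii}=-\sum_jm_{ij}$. The map $m\mapsto m'$ is bijective, so such an
element has rank $4$ exactly when $m$ and $m'$ both have rank $1$. Write
$m_{ij}=v_iv_j$ and $s=\sum v_i$, so that $m'_{ii}=-sv_i$. If $v$ has
$r\ge3$ nonzero entries and $m'$ has rank $1$, then $m'_{ii}=v_i^2$. So each
of these entries is $-s$, and $s=-rs$, which is impossible. If $v$ has two
nonzero entries, then $m'$ has rank $1$ exactly when their ratio is a
primitive cube root of unity $\zeta$.

Up to scalars, the elements of $K\cap N$ of rank $4$ therefore correspond
to the points
$$v=\varepsilon_i,\qquad v=\varepsilon_i+\zeta^{\pm1}\varepsilon_j
\quad(i<j)$$
of $\PP^{n-1}$, where the $\varepsilon_i$ are the standard basis vectors.
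The point $\varepsilon_i$ corresponds to $y_i$. In $V=\C^n\otimes U$, the
element attached to $v$ has support $(v\otimes U_1)\oplus(v'\otimes U_2)$,
where $v'$ is obtained from $v$ by inverting $\zeta$. Consequently, three
of the points are noncollinear exactly when the sum of the corresponding
elements has rank $12$. So conjugation permutes this finite set of points
and preserves collinearity.

Suppose that three of the points are collinear, but not on a coordinate
line. Every coordinate that occurs must occur in at least two of them. So
they have the form $\varepsilon_i+\zeta_1\varepsilon_j$,
$\varepsilon_j+\zeta_2\varepsilon_k$, $\varepsilon_k+\zeta_3\varepsilon_i$,
with cube roots of unity $\zeta_1,\zeta_2,\zeta_3$. But the determinant
$1+\zeta_1\zeta_2\zeta_3$ is not zero. Hence the only lines containing three
of the points are the coordinate lines. Each $\varepsilon_i$ lies on
$n-1\ge2$ of these, and each of the other points lies on just one. So
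conjugation permutes the lines $\C y_i$, as required.
\end{proof}

\begin{proof}[End of the proof of theorem~\ref{thm:p}]
By lemma~\ref{lemma:real}, the span of $a_1,\dots,a_n$ is the
complexification of a subspace of $\NS(X)\otimes\R$. By
lemma~\ref{lemma:K}, this subspace has dimension $n$, and it is totally
isotropic for the form $(a,b)\mapsto a\cdot b\cdot L^{\dim X-2}$, where $L$
is ample. By the Hodge index theorem this form is Lorentzian, so its
totally isotropic subspaces have dimension at most $1$. This is a
contradiction.
\end{proof}

The proof of theorem~\ref{thm:main} depends on harmonic maps, for which we
have no substitute in characteristic $p$. So the following is left open.

\begin{quest}
Let $S$ have nonempty boundary and genus at least $4$. Can the profinite
completion of $\Mod(S)$ be the \'etale fundamental group of a smooth
projective variety over an algebraically closed field?
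\end{quest}

\end{document}
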